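\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\sR{{\mathsf R}}
\def\om{\omega}
\def\eps{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\diam}{diam}
\def\pmn{\par\medskip\noindent}
\def\psn{\par\smallskip\noindent}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]

\begin{document}
\title{Wegner bounds, many-body localisation and period doubling
for driven nearest-neighbour spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an infinite spin chain with a weak nearest-neighbour interaction,
placed in a strong random field which has a weak time-periodic component.
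We prove complete many-body localisation, with no hypothesis on level
statistics. For a chain with Ising symmetry we obtain a discrete time
crystal of infinite lifetime. The proof rests on a Wegner-type bound for
differences of quasi-energies.
\end{abstract}

\section{Introduction. The results}

The system studied here is an infinite chain of spins $1/2$, or,
equivalently, of hard-core particles on $\Z$ at arbitrary density. Let
$X_x,Y_x,Z_x$ be the Pauli matrices at site $x$, and $\cA$ the norm closure
of the local operators. The Hamiltonian has period $1$ in time:
$$\begin{array}{l}
\displaystyle H(t)=H_0+\sum_x\Phi_x(t)+\sum_x\sum_{P\in\cG_x}b_P(t)P,
\qquad \cG_x=\{X_x,Y_x,Z_x\},\\
\displaystyle H_0=\sum_x\big(h_xZ_x+g_xX_xX_{x+1}+f_xX_x\big).
\end{array}\eqno(1.1)$$
Only the external fields $h_x$ and $b_P$ are random. We fix an arbitrary
$A\ge2$, let $\gamma>0$ be small, and assume the following.
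\pmn
(I) {\sl The variables $h_x\in[-1,1]$ are independent, with densities
bounded by $A$.}
\pmn
(II) {\sl $\gamma^A\le|g_x|\le\gamma$ and $|f_x|\le\gamma$. The operator
$\Phi_x(t)$ is self-adjoint, measurable in $t$ and acts on the sites
$x,x+1,x+2$. It has norm at most $\gamma$ and vanishes for
$0\le t\le\gamma^A$.}
\pmn
(III) {\sl For each $j\ge1$ divide $[2^{-j},2^{-j+1})$ into $2^j$ equal
slots. On each of them $b_P$ is a constant, uniformly distributed on
$[-a_j,a_j]$, where $a_j=\gamma^Ae^{-j^2}$. These constants are independent
of each other and of the $h_x$.}
\pmn
For $\Phi=0$ this is the mixed-field Ising chain, shaken by an on-site field
of size $\gamma^A$. Another example is the random-field Heisenberg chain in
which two of the three couplings pause for a fraction $\gamma^A$ of each
period. Let $F$ be the automorphism of $\cA$ given by the Heisenberg
evolution over one period.

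\pmn{\bf Theorem 1.} {\sl There are absolute constants $c,C>0$ such that for
$\gamma<\gamma_0(A)$ the following holds. Almost surely there exist an
automorphism $\alpha$ of $\cA$ and radii $\ell_x\ge1$, with
$\sup_x{\mathbb E}\,\ell_x^s<\infty$ for every $s$, such that:
\psn
{\rm(i)} the operators $\tau_x=\alpha(Z_x)$ are conserved:
$F(\tau_x)=\tau_x$ for all $x\in\Z$;
\psn
{\rm(ii)} if $O$ acts at $x$, $\|O\|\le1$ and $\ell\ge\ell_x$, then
$\alpha(O)$ and $\alpha^{-1}(O)$ are within $\gamma^{c\ell}$ of operators
supported in $[x-C\ell,x+C\ell]$;
\psn
{\rm(iii)} for the same $O,\ell$ and every $n\in\Z$, $F^n(O)$ is within
$|n|\gamma^{c\ell}$ of an operator supported in $[x-C\ell,x+C\ell]$;
\psn
{\rm(iv)} for each $x$, $\|\tau_x-Z_x\|\le\gamma^c$ with probability at
least $1-\gamma^c$.}
\pmn

The $\tau_x$ generate a maximal abelian subalgebra, so they form a complete
set of local integrals of motion. Assertion (iii) is the logarithmic light
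cone. By (i) and (iv), most spins remember their initial value at all times,
whatever the initial state. Thus the drive does not heat the chain to
infinite temperature.

The second result concerns the nearest-neighbour chain
$$H(t)=\sum_x\Big[\big(h_x+b_x(t)\big)Z_xZ_{x+1}+g_xX_x
+b'_x(t)X_xX_{x+1}+\Phi_x(t)\Big].\eqno(1.2)$$
Here $h,g,\Phi,b,b'$ obey (I)--(III), and $\Phi_x(t)$ acts on $x,x+1$ and
commutes with $X_xX_{x+1}$. Now let $F$ be the evolution over one period,
followed by the global spin flip $\prod_xX_x$.

\pmn{\bf Theorem 2.} {\sl Theorem 1 holds for this $F$, with {\rm(i)}
replaced by $F(\tau_x)=-\tau_x$. In particular, for each $x$, with
probability at least $1-\gamma^c$,}
$$\sup_{n\in\Z}\big\|F^n(Z_x)-(-1)^nZ_x\big\|\le2\gamma^c.\eqno(1.3)$$

Wegner bounds for two interacting particles were derived by Chulaevsky and
Suhov \cite{CS1} from monotonicity, through Stollmann's lemma. Localisation
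for any fixed number of particles followed in \cite{CS2,AW}. At positive
density one must control differences of eigenvalues, which are not monotone.
Imbrie \cite{Im} derived many-body localisation from an unproved bound on
such differences, called limited level attraction. De Roeck, Giacomin,
Huveneers and Pro\'sniak \cite{DGHP} obtained it unconditionally on segments
without resonances, an event of exponentially small probability. Elgart and
Klein \cite{EK} treat fixed energy intervals at the bottom of the spectrum of
the XXZ chain. See \cite{Hu,SS} for the state of the problem. For driven
chains, localisation was predicted in \cite{PPHA,LDM,ADH} and period
doubling in \cite{KLMS,EBN}; the rigorous theory of \cite{ADHH,EBN2} covers
long but finite times. To our knowledge, Theorems 1 and 2 are the first
unconditional proofs of these two predictions. They do not cover
time-independent Hamiltonians.

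The reason is that the drive is what replaces Imbrie's hypothesis. In
Section 2 we show that two quasi-energies rarely come close if some random
parameter distinguishes the two states, and that the on-site drive supplies
such a parameter. Section 3 inserts this into an induction on scales.
Its outline, with small rotations and exact diagonalisation of rare blocks,
is due to \cite{Im}. The resummation of crowded diagrams and the joint
estimate of denominators through a Jacobian follow ideas of \cite{Im,DGHP}.
No result of those papers is assumed. Three lemmas stated in Section 3 are
proved in Sections 4 and 5.

\section{Wegner-type bounds. Observability}

\subsection{Notation}

Define $m$ by $e^{-3m}=10\gamma$. It is taken large at the very end,
depending on $A$ and on all other constants. We write $\Gamma^{+r}$ for the
$r$-neighbourhood of $\Gamma\subset\Z$, and $\cA_W$ for the operators
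supported in $W$. The normalised trace $\tr$ defines a scalar product and a
norm $\|\cdot\|_2$, with $\|OO'\|_2\le\|O\|\,\|O'\|_2$.

Along with (1.1) we treat the {\it even case}. There $f_x=0$, each $\Phi_x$
commutes with the parity $\prod_yZ_y$, and $\cG_x=\{Z_x,X_xX_{x+2}\}$. A
{\it string over} $\Gamma$ is a product of Pauli matrices at sites of
$\Gamma$. In the even case it is instead a self-adjoint even monomial in the
Majorana operators $c_{2x}=X_x\prod_{y<x}Z_y$ and
$c_{2x+1}=Y_x\prod_{y<x}Z_y$, $x\in\Gamma$. Such a monomial is a local
operator, and it commutes with every even operator supported in an interval
disjoint from $\Gamma$.

Write $H(t)=\sum h_xZ_x+\sum V_x(t)$, where $V_x$ is assigned to
$\{x,x+1,x+2\}$ and $\|V_x\|\le e^{-3m}$. Let $H_W$ be the sum of the terms
assigned to subsets of $W$. For finite $W$ let $U_W(t)$ be its propagator,
and put $\cU_WO=U_W(1)OU_W(1)^*$. The Dyson series around $\sum h_xZ_x$
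gives the usual propagation bound:
\psn
(LR) {\sl for times at most $1$ and $\ell\ge10$, the evolution of
$P\in\cG_x$ is determined up to $e^{-m\ell}$ by the terms in $x^{+\ell}$.}
\psn
A {\it parameter} $\om_p$ is one of the $h_x$ or one of the constants in
(III). Let $\rho_p$ be the supremum of its density. Set
$$G_p=\int_0^1U_W(t)^*\,\frac{\partial H_W(t)}{\partial\om_p}\,U_W(t)\,dt,
\qquad \varphi_O(\cdot)=\tr\big((OO^*-O^*O)\,\cdot\,\big).\eqno(2.1)$$
Since the slots are disjoint, $\sum_p\|G_p\|\le4|W|$.

\subsection{A substitute for Stollmann's lemma}

\begin{Lem} Let $0<s\le1$. The probability that some $O\in\cA_W$ satisfies
$$\|O\|_2=1,\qquad\|\cU_WO-O\|_2\le\eps,\qquad|\varphi_O(G_p)|\ge s
\eqno(2.2)$$
is at most $C\rho_p4^{|W|}\eps/s^3$.
\end{Lem}
\proof We may assume $\eps\le s/100$. Fix all parameters except $\om_p$, and
consider the self-adjoint operator $\cL=(\cU_W-\cU_W^*)/2i$ on $\cA_W$. We
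have $\cU_W'=-i\,\cU_W\ad G_p$, $\|\cL'\|\le2$ and $\|\cL''\|\le4$. Also
$\langle O,[G_p,O]\rangle=\varphi_O(G_p)$. So (2.2) gives
$\|\cL O\|_2\le\eps$ and $|\langle O,\cL'O\rangle|\ge s/2$. If $\Pi$ is the
spectral projection of $\cL$ on $[-u,u]$, $u=16\eps/s$, it follows that
$\|\Pi\cL'\Pi\|\ge s/4$.

Let $\phi(\lambda)=(\lambda^2+u^2)^{1/2}$. In an eigenbasis of $\cL$, the
classical formula behind the convexity of trace functions reads
$$\big(\Tr\phi(\cL)\big)''=\Tr\phi'(\cL)\cL''+\sum_{a,b}
\frac{\phi'(\lambda_a)-\phi'(\lambda_b)}{\lambda_a-\lambda_b}\,
|\cL'_{ab}|^2.$$
The last sum is non-negative, and it is at least $s^2/(48u)$ when (2.2) has
a solution. As $|\phi'|\le1$, its integral over $\om_p\in[-1,1]$ is at most
$12\cdot4^{|W|}$. \qed

\subsection{What the drive can observe}

The next lemma is a quantitative statement of H\"ormander type. As in
quantum control \cite{BBBG}, its source is the Lie algebra generated by local
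controls. The point is that $n$ sites spread over a length $n^2$ cost only
about $e^{-n^3}$.

\begin{Lem} Let $n\ge m$, $x\in\Z$ and $W_0=x^{+n^{3.02}}$. Outside an event
of probability at most $e^{-n/2}$, determined by the parameters in $W_0$,
the following is true. Let $W\supset W_0$ be finite and let $\varphi$ be any
Hermitian functional on $\cA_W$ with $\|\varphi\|\le2$. Suppose that
$|\varphi(Y)|\ge5^{-n}$ for a non-scalar string $Y$ over a set
$\Gamma\subset x^{+n^2}$ with $|\Gamma|\le n$. Then some parameter in
$x^{+2n^2}$ satisfies
$$\rho_p\le e^{n^{3.01}},\qquad|\varphi(G_p)|\ge e^{-n^{3.01}}.$$
\end{Lem}
\proof In this proof $C$ may depend on $A$. Discard the event that
$|h_y|<e^{-n}$ for some $y\in W_0$, and fix $h$. Restrict the Hamiltonian to
$W_0$; then $\|\ad H_0\|,\|\ad H(t)\|\le n^4$.

{\it 1. Commutators.} Call $(i\ad H_0)^\nu P$, $P\in\cG_y$, a generator of
order $\nu$. We claim that $Y$ equals an iterated commutator of $s\le Cn$
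generators, of total order at most $K=Cn^2$, times a scalar of modulus at
most $e^{Cn^3}$.

Let $y<z$. In $(\ad H_0)^\nu Z_y$ a newly reached site carries $X$, which
must be turned by the field $h$ before the next bond can act. Hence for
$\nu=2(z-y)-1$ exactly one term reaches $z$, and
$$[Z_z,(\ad H_0)^\nu Z_y]=\lambda\,Y_yZ_{y+1}\cdots Z_{z-1}Y_z,\qquad
|\lambda|\ge(\gamma^Ae^{-n})^{z-y}.\eqno(2.3)$$
Commutators with $Z_y$ and $Z_z$ change either end to $X$.

For (1.1), the case $z=y+1$ and on-site commutators give all strings on two
adjacent sites. We then obtain $X_yZ\cdots ZX_z$ and
$Y_yZ\cdots ZX_zX_{z+1}$, whose commutator is a multiple of $Z_yX_{z+1}$.
So any string on two sites at distance $d$ needs $C$ generators, of total
order $Cd$. Commuting with such strings, we add the sites of $Y$ one at a
time, from left to right.

In the even case, (2.3) and the $Z_y$ give every bilinear $c_ac_b$, at order
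$C|a-b|$. Commuting with $c_ac_b$ replaces $c_a$ by $c_b$ in an even monomial
which contains $c_a$ but not $c_b$. As $X_yX_{y+2}$ is quartic, four
replacements give any quartic monomial. Let $M_l=c_{a_1}\cdots c_{a_{2l}}$
with $a_1<a_2<\cdots$, and let $b=a_{2l+2}+1$. Then $M_{l+1}$ is proportional
to $[[M_l,c_{a_{2l}}c_b],\,c_{a_{2l}}c_{a_{2l+1}}c_{a_{2l+2}}c_b]$.

In both cases the distances used add up to at most $Cn^2$, which proves the
claim. By Jacobi's identity, $Y$ is a combination of nested commutators
$[T_1,[T_2,\dots,T_s]]$ of these generators, with coefficients of total
modulus at most $e^{Cn^3}$.

{\it 2. Slots.} We use the slots with $j=\lceil n\log^2n\rceil$. They have
length $\tau=4^{-j}$ and amplitude $a=a_j$, and they lie in $[0,\gamma^A]$,
where $\Phi=0$. Divide them into consecutive groups of $2Ks$ slots. Consider
one group, count time from its beginning, and put
$P(t)=e^{itH_0}Pe^{-itH_0}$.

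Allot the $l$-th batch of $2K$ slots to $T_l=(i\ad H_0)^{\nu}P$. For a
polynomial of degree less than $2K$, the $\nu$-th derivative at $0$ is a
combination of its integrals over these slots. Lagrange interpolation of the
primitive bounds the weights by $\tau^{-\nu-1}n^{CK}$. By Taylor's formula,
the same combination of the integrals of $P(t)$ equals $T_l$ up to
$n^{CK}\tau^K$. The resulting error in $Y$ is at most
$e^{Cn^3}n^{CK}\tau^K\ll5^{-n}$. So if a functional $\psi$ has
$\|\psi\|\le2$ and $|\psi(Y)|\ge5^{-n}/4$, there are integrals
$\bar P_l=\int P_l(t)\,dt$, over $s$ slots in increasing order, with
$$\big|\psi\big([\bar P_1,[\bar P_2,\dots,\bar P_s]]\big)\big|
\ge\exp(-Cn^3\log^2n).\eqno(2.4)$$

{\it 3. One group.} Let $U$ be the true propagator from the beginning of the
group, and $f=\psi(\int U^*P_sU\,dt)$, the integral being over the last of
these $s$ slots. Expand $f$ by the Dyson series in the variables $\om_p/a$
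of the group. They are uniform on $[-1,1]$, and there are at most $n^C$ of
them. By (2.4), one coefficient has modulus at least
$a^{s-1}\exp(-Cn^3\log^2n)\ge a^{C_*n}$, for a suitable integer $C_*$. Put
$\eps=a^{2C_*n}$ and $N=10C_*n$. The terms of degree above $N$ contribute
less than $\eps^2/10$.

Expansion in products of Legendre polynomials shows that the coefficients
and the supremum of a polynomial of degree $N$ are at most $n^{CN}$ times
its $L^2$ norm. So the modulus of the polynomial exceeds half of its $L^2$
norm with probability at least $n^{-CN}$. Therefore
$$\P(|f|\ge\eps)\ge n^{-CN}.\eqno(2.5)$$

{\it 4. All functionals at once.} For a slot of any group, define $\hat G_p$
as in (2.1), but with the propagator starting at $t_0=2^{-j}$. By the Dyson
and Taylor expansions, for all values of the drive, $\hat G_p$ lies within
$\eps^2$ of one fixed space $\mathcal V$. This space is spanned by $Y$ and
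the nested commutators of at most $N+1$ generators of order at most $n^4$.
Hence $\dim\mathcal V\le n^{CN}$. Among the Hermitian functionals of norm at
most $2$, choose a family whose restrictions to $\mathcal V$ are
$\eps^2$-dense. It needs at most $\exp(n^{CN})$ members.

Take a member $\psi$ with $|\psi(Y)|\ge5^{-n}/2$ and evolve it from $t_0$.
At the start of each group it depends only on the earlier groups, and its
value on $Y$ has changed by at most $2n^42^{-j}$. So (2.5) applies
conditionally to each of the $2^jn^{-C}$ groups. The probability that
$|\psi(\hat G_p)|<\eps$ for all $p$ is at most $\exp(-2^jn^{-CN})$. Since
$j\gg N\log n$, we can sum this over the family and over $Y$.

Finally, given $W$ and $\varphi$, evolve $\varphi$ up to $t_0$, restrict it
to $\cA_{W_0}$, and approximate it by a member of the family. By (LR),
passing from $W_0$ back to $W$ costs less than $\eps^2$. We get
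$|\varphi(G_p)|\ge\eps/2\ge\exp(-Cn^3\log^4n)$, with $\rho_p\le1/a$. \qed

\section{The induction on scales. Proof of Theorems 1 and 2}

Put $L_k=(3/2)^k$ and fix $k_0$ with $L_{k_0}\ge1000$. We use small absolute
constants, chosen in the order
$$\eta\le1/20,\qquad\kappa=\eta/4,\qquad\beta\ll\kappa,\qquad
\theta=\beta/200.$$
Constants denoted by $C$ do not depend on them.

\subsection{Blocks}

Let $r_n=m^{(1.9)^n}$. A {\it block} of level $n\ge1$ is a union $B$ of at
most five intervals of diameter at most $6r_{n-1}$, with $\diam B\le12r_n$.
Its {\it stage} is the least $k$ with $L_k\ge r_{n-1}^{3.04}$. We denote by
$j(B)$ the least $j$ with $L_j\ge r_{n-1}$. A family of blocks is
{\it admissible} if any two of them, of stages $k\le k'$, are at distance at
least $L_k^{7/6}$. Fix such a family.

For $B$ of stage $k$ let $N(B)=B^{+9L_k}$. The possible stages grow
geometrically, so for every interval $I$
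$$\sum_{B:\ {\rm stage}\le k}|I\cap N(B)|\le|I|/100+40L_k.\eqno(3.1)$$
Near a block we have more. Suppose $B$ has stage at least $j$, and $N(B')$
comes within $CL_j$ of $B$, where $B'\ne B$ has stage $i$. Then separation
gives
$$L_i\le CL_j/\sqrt m.\eqno(3.2)$$
So for $B$ of stage $k$ we can choose, by a fixed local rule, sets
$$B^{+3L_j}\subset\Gamma_j\subset B^{+4L_j}\quad(j(B)\le j\le k),\qquad
B^{+6L_k}\subset\Omega\subset B^{+7L_k},$$
each of which contains or avoids every set $\Omega$ of an earlier stage.
Each $\Gamma_j$ is a union of at most five intervals. We call the interval
$\Omega$ the {\it zone} of $B$, and write $Q=\Gamma_k$.

A site is {\it alive} at stage $k$ if it lies in no zone of stage at most
$k$. Let $\mu_k(I)$ count the alive sites of $I$. Let $F_k$ be the union of
the blocks of stage greater than $k$ and of those gaps in this union that
have fewer than $2L_k$ sites. The components of $\Z\setminus F_k$ are called
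{\it chambers}. By (3.1) and (3.2), each has at least $L_k$ alive sites.

\subsection{Diagrams. One stage of the construction}

A periodic unitary $U(t)$ transforms a Hamiltonian $H$ into
$U^*HU-iU^*\dot U$. We make a sequence of such transformations, and keep the
result in the form $D(t)+V(t)$, where $D$ is diagonal in the eigenbasis of
the $Z_x$.

A {\it monomial} is an operator $|\sigma\rangle\langle\sigma'|$ on an
interval $I$. Its {\it active} sites are those where $\sigma\ne\sigma'$. A
{\it diagram} $g$ is a finite tree which records how a term was produced. It
carries a monomial $e(g)$, with interval $I(g)$ and active set $\act g$, and
a periodic coefficient $c(g)$. The {\it footprint} of a leaf consists of the
sites of its interval that were alive when it was created. The {\it weight}
$w(g)$ is the sum of the sizes of the footprints of the leaves. Terms whose
coefficient happens to vanish are retained, so the list of diagrams depends
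only on the blocks. In the even case only even monomials are used.

The operator $V$ is a sum of terms $c(g)e(g)$. The terms of $D$ are fields
$h_xZ_x$, diagonal diagrams, and the zone terms defined below. Initially
$D=\sum h_xZ_x$, and the matrix elements of the $V_x$ are leaves of weight
$3$. Stage $k=0,1,\dots$ has three steps.

\pmn{\it Step 1: rotations.} Let $B$ be a block of stage $k$. Let $K_B(t)$
be the sum of the terms of $D$ meeting $Q$ and of the diagrams of $V$ that
have weight less than $L_k$ and meet the convex hull of $B$. These terms have
length less than $2L_k$, by (3.1), (3.2) and (b) below. So $K_B$ acts in
$\Omega$ and conserves the spins of $\Omega\setminus Q$.

Let $U_B$ be its propagator. Write $U_B(1)R_0=R_0e^{-iD_\Omega}$, where
$D_\Omega$ is diagonal and $R_0$ is a unitary conserving these spins (and the
parity, in the even case). To fix the labels, cut the circle at a multiple of
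$2\pi4^{-|\Omega|}$ lying at distance at least $4^{-|\Omega|}$ from all
eigenphases. In each conserved sector, list the eigenphases in increasing
order from the cut. The phases of the columns $\psi_\sigma$ of $R_0$ are
arbitrary.

The periodic unitary $R(t)=U_B(t)R_0e^{itD_\Omega}$ turns $K_B$ into the
{\it zone term} $D_\Omega$, and commutes with the rest of $D$. Any other
diagram of $V$ meeting zones of stage $k$ is extended to contain them,
conjugated, and expanded in monomials. This adds one {\it rotation vertex}.
It does not increase the coefficient, and changes the active set only in the
sets $Q$.

\pmn{\it Step 2: resummation.} A diagram of $V$ is {\it free} if it lies in
a chamber. If $k\ge k_0$, remove each free diagram with
$\mu_k(I(g))<(1-\eta)w(g)$. Enlarge its interval inside the chamber (to the
right as far as possible, then to the left) until it has
$$w'=\max\{\mu_k(I(g)),\lceil0.9L_k\rceil\}\le(1-\eta)w(g)\eqno(3.3)$$
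alive sites, and expand in monomials. For each monomial, the sum of all
these contributions becomes one new leaf, of weight $w'$.

\pmn{\it Step 3: gates.} A free diagram is {\it short} if $w<L_{k+1}$. Short
diagrams and terms of $D$ have length at most $50L_k$. Let $v$ be short and
not diagonal, with monomial $|\sigma\rangle\langle\sigma'|$ on $[a_0,b_0]$.
Given the spins $\xi$ outside this interval, put
$$d(t)=D(\sigma,\xi;t)-D(\sigma',\xi;t),\qquad
\langle d\rangle=\big|1-e^{i\int_0^1d}\big|,\qquad
\sR=(d-i\partial_t)^{-1}.$$
On bounded periodic functions, $\|\sR\|\le1/\langle d\rangle$. The operator
$S_v=e(v)\,\sR c(v)$ solves $[S_v,D-i\partial_t]=-c(v)e(v)$.

To expand $S_v$, replace the spins outside $[a,b]\supset[a_0,b_0]$ by $+$,
and telescope in $a$ and $b$. For $a<a_0$, $b>b_0$, let the indices
$11,01,10,00$ refer to $[a,b]$, $[a+1,b]$, $[a,b-1]$, $[a+1,b-1]$. The
corresponding term is
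$$\begin{array}{l}
\sR_{11}-\sR_{01}-\sR_{10}+\sR_{00}
=-\sR_{11}(d_{11}-d_{01}-d_{10}+d_{00})\sR_{01}\\[2pt]
\quad+\,\sR_{11}(d_{11}-d_{10})\sR_{10}(d_{10}-d_{00})\sR_{01}
+\sR_{10}(d_{10}-d_{00})\sR_{01}(d_{01}-d_{00})\sR_{00}.\end{array}$$
If $a=a_0$ or $b=b_0$, at most one resolvent identity is needed. Each
difference involves only diagrams of $D$ which meet $\act v$ and contain $a$,
$b$ or both. Fields and zone terms do not occur, by (c) below.

We expand the differences into these diagrams, called {\it tails}. So $S_v$
is a sum of {\it $S$-diagrams}. Each has interval $[a,b]$ and active set
$\act v$, and its children are $v$ and at most two tails. The children cover
$[a,b]$, and determine the monomial up to a bounded number of choices. We
call this occurrence of $v$ a {\it node} of stage $k$. Its {\it loss} is
$3\log^+(1/\min\langle d\rangle)$, the minimum being over the at most four
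functions $d$ used.

Divide $\Z$ into cells of $\lceil L_k\rceil$ sites. For each cell, let $S$ be
the sum of the $S_v$ with $a_0$ in the cell. All rules respect adjoints, so
the {\it gate} $e^{-S}$ is unitary. Arrange the gates in $C$ layers, each
with disjoint supports, and apply the layers in turn.

The short non-diagonal diagrams cancel. Every new term is an iterated
commutator of a diagram of $V$ with $S$-diagrams, taken in the order of their
gates, with a numerical factor of modulus at most $1$. We write out the
commutators as products, adding one {\it product vertex} for each. We keep
only those in which one of the two factors has an active site in the
interval of the other, since the rest vanish. The interval of a product is
the union of the intervals, and its active set is the symmetric difference of
the active sets. Lastly, we move the short diagonal diagrams to $D$.

\pmn
The following properties hold by induction.
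\psn
(a) Before Step 2, free diagrams have $w\ge L_k$. After it they have
$w\ge0.9L_k$ and, if $k\ge k_0$, $\mu_k(I(g))\ge(1-\eta)w\ge0.8L_k$. New
products of free diagrams have $w\ge1.8L_k>L_{k+1}$. The diagrams rotated in
Step 1 have $w\ge L_k$, because the other blocks are far away.
\psn
(b) Each alive site of $I(g)$ is in a footprint, so $\mu_k(I(g))\le w(g)$.
\psn
(c) If $\act g$ meets a zone that has been rotated, then $I(g)$ contains it.
\psn
(d) Let $\alpha^k_t(O)=U(t)OU(t)^*$, where $U$ is the product of all
transformations up to Step 1 of stage $k$. This map and its inverse enlarge
supports by at most $CL_k$. The diagrams and transformations inside an
interval, up to stage $k$, depend only on parameters and Step 1 choices
within distance $CL_k$. Of the blocks they use only the trace on this window
and the stages, truncated at $k+1$.
\psn
(e) No $S$-diagram, enlarged interval or rotation used so far contains a site
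adjacent to a chamber $\mathcal C$. Hence the terms of $D+V$ inside
$\mathcal C$ form the transform of $H_{\mathcal C}$.

\begin{Lem} At most $e^{Cw}$ diagrams of weight $w$, of all kinds and stages,
contain a given site.
\end{Lem}

\subsection{Successful stages and bad sites}

Let $\lambda(g)$ be the sum of the losses of the nodes in $g$. We say that
$e$ {\it changes the label at $i$} if $e=\Pi_\sigma e\Pi_{\sigma'}$ with
$\sigma_i\ne\sigma'_i$. Here $\Pi_\sigma,\Pi_{\sigma'}$ project on
configurations of the set formed by $i$ and the rotated zones containing $i$.

\begin{Def} Stage $k$ is successful if, after Step 2, the following hold.
\psn
{\rm(S1)} Let $e$ be local, change the label at $i$, and have $\|e\|_2=1$.
Put $O=\alpha_0^k(e)$, and let $W$ be a finite set containing the supports of
$e$ and $O$. Then some parameter within $20L_k$ of $i$ has
$\rho_p\le Ae^{L_k}$ and $|\varphi_O(G_p)|\ge e^{-L_k}$.
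\psn
{\rm(S2)} $\langle d\rangle\ge e^{-\theta mL_k}$ for any two distinct
configurations that differ only within an interval of a chamber, of length
at most $50L_k$.
\psn
{\rm(S3)} $\lambda(g)\le\kappa mw(g)$ for every short diagram.
\end{Def}

As long as the stages are successful, all leaves obey
$\|c(g)\|_\infty\le e^{-mw(g)}$, and all diagrams obey
$$\lambda(g)\le2\kappa mw(g),\qquad
\|c(g)\|_\infty\le e^{-(1-2\kappa)mw(g)}.\eqno(3.4)$$
Indeed, the children of an $S$-diagram satisfy (S3), and its new loss is at
most $3\theta mL_k\le4\theta mw(v)$. Weights and losses add under products.
The bound for new leaves follows from (3.3), (3.4) and Lemma 3.1, since
$1-2\kappa>1-\eta$. Consequently
$$\sum_{g:\ x\in I(g),\ w(g)\ge w}\|c(g)\|_\infty\le e^{-0.9mw},\eqno(3.5)$$
and each gate of stage $k$ is within $e^{-mL_k/2}$ of the identity. In
particular all expansions converge. For Steps 1 and 2 of stage $k$ these
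bounds need only the success of the earlier stages.

Here is how denominators are related to Lemma 2.1. Let $\sigma,\sigma'$
differ only in an interval $I$ of a chamber $\mathcal C$, with
$|I|\le CL_k^2$. Let $e$ be $|\sigma\rangle\langle\sigma'|$ on
$I^{+50L_k}\cap\mathcal C$, normalised in $\|\cdot\|_2$. Then $[D,e]=de$. By
(e) and (3.5), $\alpha^k_t(e^{-i\int_0^td}e)$ solves
$i\dot O=[H_{\mathcal C},O]$ up to an error of $\|\cdot\|_2$-norm at most
$e^{-mL_k/2}$. Hence
$$O=\alpha_0^k(e),\quad W=I^{+CL_k}\cap\mathcal C\quad\Longrightarrow\quad
\|\cU_WO-O\|_2\le\langle d\rangle+e^{-mL_k/2}.\eqno(3.6)$$

Fix a constant $C_1$, larger than the locality constants that occur in the
proofs. Let $\mathcal M(x,k)$ be the following event. The parameters in
$x^{+C_1L_k}$ can be extended to $\Z$ within their allowed ranges, and an
admissible family and the Step 1 choices can be selected, so that all stages
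before $k$ are successful while (S3) fails at stage $k$ for a diagram
containing $x$. This event is a projection of a Borel set, so it is
universally measurable.

\begin{Lem} $\P(\mathcal M(x,k))\le e^{-cmL_k}$.
\end{Lem}

\begin{Def} The site $x$ is $k$-bad, and $x^{+C_1L_k^4}$ is a bad box, if one
of the following occurs.
\psn
{\rm(B1)} {\rm(2.2)} has a solution with $\eps=2e^{-\theta mL_k}$,
$s=e^{-L_k}$ and $\rho_p\le Ae^{L_k}$, for some union $W$ of at most five
intervals of the box with $|W|\le C_1L_k$.
\psn
{\rm(B2)} $L_k\ge m$, and the exceptional event of Lemma 2.2 occurs at $x$
for $n=\lceil C_1L_k\rceil$.
\psn
{\rm(B3)} $\mathcal M(x,k)$ occurs.
\end{Def}

This notion does not refer to any particular family of blocks, and depends
only on the parameters in the box. Each site has at most $C_Ae^{L_k}$
parameters with $\rho_p\le Ae^{L_k}$. So Lemmas 2.1, 2.2 and 3.2 give
$$\P(x\hbox{ is $k$-bad})\le e^{-c(m+L_k)}.\eqno(3.7)$$

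\begin{Lem} Almost surely there is an admissible family such that every bad
box lies in a block. A given site lies in a block of level $n$ with
probability at most $\exp(-cm(1.95)^n)$.
\end{Lem}

From now on we use this family. The components of a block of level $n$ have
length at most $31r_{n-1}$. Therefore no site of a chamber of stage $k$ is
$k$-bad, and no site of a block $B$ is $j$-bad for $j\ge j(B)$.

\subsection{The induction step}

\begin{Lem} Every stage is successful. Moreover, for each block $B$, every
column $\psi_\sigma$ of $R_0$ is within $e^{-mL_{j(B)}/4}$ of a unit vector
with definite spins outside $\Gamma_{j(B)}$ (and definite parity, in the even
case).
\end{Lem}
\proof Assume both assertions before stage $k$.

{\it The columns.} Let $B$ have stage $k$ and let $\psi$ be a column. By
downward induction on $j$ we find a unit vector $\psi^j$, with definite spins
outside $\Gamma_j$, such that $\|\psi-\psi^j\|\le e^{-mL_j/4}$. Take
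$\psi^k=\psi$, and let $j(B)\le j<k$.

Let $K^j$ be $K_B$ without its diagrams of weight at least $L_j/2$. By (3.2),
no rotation of a stage between $j$ and $k-1$ comes near $B^{+CL_j}$. The other
operations from stage $j$ on involve only weights at least $0.9L_j$. So near
$B$ the terms of $K^j$ were already present at stage $j$. Its diagrams from
$V$ were not free then, and so lie in $B^{+2L_j}$. Thus $K^j$ conserves all
spins outside $\Gamma_j$.

Fix the spins outside $\Gamma_{j+1}$ as in $\psi^{j+1}$. Let
$\chi(t),\chi'(t)$ be Floquet solutions for $K^j$ in this sector, with
multipliers $z,z'$, and with definite but different spins on
$\Gamma_{j+1}\setminus\Gamma_j$. Multiply $|\chi(t)\rangle\langle\chi'(t)|$,
acting on $\Gamma_{j+1}$, by the projection on the fixed spins within distance
$L_j$, and normalise. By (3.5), the result $e(t)$ solves the evolution
equation of the stage $j$ Hamiltonian up to $e^{-mL_j/3}$. Hence, with
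$O=\alpha^j_0(e(0))$ and $W=B^{+CL_j}$,
$$\|\cU_WO-O\|_2\le|z-z'|+e^{-mL_j/3}.$$
Since $e(0)$ changes a label, (S1) applies at stage $j$. The sites of $B$ are
not $j$-bad, so $|z-z'|\ge e^{-\theta mL_j}$.

On the other hand, $\|K_B-K^j\|\le|\Omega|e^{-0.45mL_j}$ and
$|\Omega|\le L_j^4$. So $\psi^{j+1}$ is an eigenvector of the monodromy of
$K^j$ up to an error $e^{-mL_j/3}$. Apart from a component of norm at most
$2e^{(\theta-1/3)mL_j}$, it lies in a spectral arc shorter than
$e^{-\theta mL_j}$. All eigenvectors in this arc have the same spins outside
$\Gamma_j$. Projecting on the arc and normalising, we obtain $\psi^j$.

{\it Condition {\rm(S1)}.} We apply the factors of $\alpha_0^k$ to $e$, the
latest first. Let $B$ be the latest block of stage at most $k$ with
$i\in Q$, and let $\Delta$ be its zone. If there is none, let $\Delta=\{i\}$.
We follow the relations $e=\Pi_\sigma e=e\Pi_{\sigma'}$ on $\Delta$, with
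errors measured in $\|\cdot\|_2$. Later rotations preserve them, because
their sets $Q$ avoid $\Delta$. The gates of each later stage $l$ add an error
$Ce^{-mL_l/2}$. If there is no block $B$, we get $\varphi_O(Z_i)$ close to
$\pm2$. As $\|[H_W,Z_i]\|\le Ce^{-3m}$, the parameter $h_i$ then has
$|\varphi_O(G_p)|\ge1$.

Otherwise, the rotation of $B$ turns the projections into those on the
orthogonal vectors $\psi_\sigma,\psi_{\sigma'}$. Replace these by nearby
vectors with definite spins outside $\Gamma_j$, $j=j(B)$. If the spins differ
at some $i'\in\Omega\setminus\Gamma_j$, repeat the argument with $i'$ and the
earlier blocks. An earlier zone containing $i'$ lies in
$\Omega\setminus\Gamma_j$, so this is legitimate. All errors add up to at most
$Ce^{-m/4}$.

If the spins agree, there is a projection, in the span of the strings over
$\Gamma_j$, which fixes the first vector and nearly annihilates the second.
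The remaining gates of stages at least $j$ hardly move this projection, and
the remaining rotations of those stages commute with it. Its image under
$\alpha_0^j$ is in the span of the strings over $\Gamma_j^{+CL_j}$, and
$\varphi_O$ is at least $1/2$ on it. This set has at most
$n=\lceil C_1L_j\rceil$ sites and lies within $n^2$ of any site of $B$. So
some string has $|\varphi_O(Y)|\ge5^{-n}$. The sites of $B$ are not $j$-bad,
and $n^{3.02}\le r^{3.04}\le L_k$, where $r=r_{l-1}$ and $l$ is the level of
$B$. Lemma 2.2 now gives the required parameter; note that
$W_0\subset\Omega\subset W$.

{\it Conditions {\rm(S2)} and {\rm(S3)}.} No site of a chamber is $k$-bad. So
(S2) follows from (3.6), (S1) and the absence of (B1), and (S3) follows from
the absence of (B3). \qed

\subsection{Proof of Theorems 1 and 2}

{\it Proof of Theorem} 1. Let $\ell_x$ be $1$ plus the largest $L_k$ such
that a block of stage $k$ lies within $C_2L_k$ of $x$, and $\ell_x=1$ if
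there is no such block. Here $C_2$ is a large constant. Since
$\log r_n=(1.9)^n\log m$, Lemma 3.3 bounds all moments of $\ell_x$, and gives
$\P(\ell_x>1)\le e^{-cm}$.

If $L_k\ge\ell_x$, no rotation of stage $k$ or later comes near
$x^{+CL_k}$. For $O$ acting at $x$, only the gates then change
$(\alpha_0^k)^{\pm1}(O)$ from $k$ to $k+1$, and they do so by at most
$Ce^{-mL_k/2}\|O\|$. So both sequences converge, and their limits are
mutually inverse automorphisms $\alpha^{\pm1}$. Choosing
$L_k\in[\ell,3\ell/2)$ and using (d), we obtain (ii). If $\ell_x=1$ we may
take $k=0$, which gives (iv).

For $L_k\ge\ell_x$, the diagrams of $V$ meeting $x^{+CL_k}$ at stage $k$ have
weight at least $0.9L_k$. Their total norm is at most $e^{-mL_k/2}$. Thus the
periodic function $\alpha^k_t(Z_x)$ solves $i\dot O=[H,O]$ up to
$2e^{-mL_k/2}$. Letting $k\to\infty$ gives (i). Finally, the terms of $D(t)$
commute, so the evolution under $D$ enlarges supports by at most $50L_k$ at
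all times. By Duhamel's formula, omitting $V$ from the evolution of
$(\alpha_0^k)^{-1}(O)$ costs at most $2e^{-mL_k/2}$ per period. This proves
(iii). \qed

\pmn{\it Proof of Theorem} 2. The Kramers--Wannier substitution
$$Z_x\mapsto Z_xZ_{x+1},\qquad X_{x-1}X_x\mapsto X_x$$
is an isomorphism from the even local operators onto the flip-invariant ones.
It moves supports by at most one site, and the chain (1.2) is the image of a
Hamiltonian of the even case. In that case all terms, gates and rotations are
even, so the whole construction is carried over to (1.2). The image of $D$
commutes with every $Z_x$. The preceding proof therefore applies, and gives
an automorphism $\alpha$ which commutes with the flip. The operator
$\tau_x=\alpha(Z_x)$ is conserved over one period and is odd under the flip.
Hence $F(\tau_x)=-\tau_x$, and (1.3) follows from (iv). \qed

\section{Multiple resonances. Proof of Lemma 3.2}

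Condition (S2) alone would allow a loss $\theta mw$ at each stage. We show
that a large total loss requires many independent coincidences.

\subsection{Selection of independent denominators}

Let $g$ be short at stage $k$, with weight $w$ and $\lambda(g)>\kappa mw$,
and let the earlier stages be successful. Nodes of one stage have disjoint
sets of leaves, so $g$ has at most $w/(0.9L_j)$ nodes of stage $j$. The nodes
with $j<k_0$ lose at most $C\theta mw$. We set them aside; in particular
$k>k_0$. By (d), all sub-diagrams lie within $CL_k$ of $I(g)$.

Let $\nu(y)$ be the number of footprints containing $y$, reduced by $1$ if
$y\in I(g)$ is alive at stage $k$. By (a) and (b), $\nu\ge0$ and
$\sum\nu\le\eta w$. Two sub-diagrams are {\it incomparable} if neither is a
subtree of the other.

A node $v$ of stage $j$ is {\it clean} if the sum of $\nu$ over
$I(v)^{+L_j}$ is at most $L_j/100$. Consider the non-clean nodes that are not
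subtrees of other non-clean nodes. Among their neighbourhoods
$I(v)^{+L_j}$ choose a subcover of multiplicity two. It shows that the union
has at most $C\sum\nu$ sites. As these nodes are incomparable,
$$\sum w(v)\le2\sum\mu_j(I(v))\le C\sum\nu\le C\eta w.$$
By (3.4), they and the nodes below them lose at most $C\eta\kappa mw$. We fix
$\eta$ so that this is at most $\kappa mw/4$.

A clean node of stage $j$ has at least $0.7L_j$ sites which lie in its own
footprints and in no others. So an interval of length $CL_j$ meets only a
bounded number of clean nodes of stage $j$.

Mark the endpoints of the components of blocks of stage greater than $k$, and
the endpoints of zones of stage in $[0.9j,k]$. A clean node of stage $j$ is
{\it regular} if there is no mark within $C_3L_j$ of it, where $C_3$ is
large. This neighbourhood then misses all those blocks and zones: a free
diagram is not inside such a block, and a clean node is not inside such a
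zone. By separation, the number of marks near $I(g)$ is at most
$C(1+k-j)+CL_k/L_j^{1.05}$. So the irregular clean nodes lose at most
$$C\theta m\sum_{j<k}L_j\big(1+k-j+L_k/L_j^{1.05}\big)\le C\theta mw.$$

Put $\delta_q=e^{-\beta mL_q}$. The {\it depth} of a node of stage $j$ is the
largest $q$ with $\min\langle d\rangle\le\delta_q^2$. By (S2), $q<j$. A node
without a depth $q\ge0.9j$ loses at most $9\beta mL_j^{0.9}$, and all such
nodes lose at most $C\beta mw$. Let $\mathcal N_q$ be the set of regular
nodes that have depth $q\ge0.9j$. Each loses at most $9\beta mL_q$. Choosing
$\beta$ small, we conclude that
$$\sum_q9\beta L_q|\mathcal N_q|\ge\kappa w/2.\eqno(4.1)$$

\begin{Lem} Given $C$, there is $C'$ such that for each interval $J$ at most
$C'$ regular nodes $v$ have $\act v\subset J$ and stage $j$ with
$L_j\ge|J|/C$.
\end{Lem}
\proof Each stage contributes a bounded number, so we may assume
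$L_j\ge10|J|$. Then $I(v)$ extends beyond $J$ by at least $L_j/3$, say to the
right. It suffices to exclude two such nodes $v,\hat v$ whose stages $j<\hat j$
differ by more than a constant. In that case $\max I(\hat v)>r:=\max I(v)$.

By regularity and (3.1), most sites of any subinterval of $I(v)^{+L_j}$ of
length $L_j/20$ are alive at stage $k$. As $v$ is clean, two incomparable
sub-diagrams cannot share such a subinterval. In particular $v$ is a subtree
of $\hat v$. Follow the path from $v$ up to $\hat v$, and call the other
children of its vertices {\it siblings}. They are incomparable with $v$ and
with each other. No rotation on the path involves a zone near $I(v)$.

Let $M=[r-L_j/10,r]$. A non-diagonal sibling meeting $M$ has length at least
$0.8L_j$: at stage $j$ every diagram of $V$ meeting $M$ is free or reaches the
distant set $F_j$, and later operations create no shorter ones. Such a
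sibling overlaps $I(v)$ in fewer than $L_j/20$ sites, so it contains
$[r,r+L_j/2]$. Hence there is at most one of them. Within $M$, active sets
add modulo $2$ along the path, and neither $v$ nor $\hat v$ has an active
site there. Therefore no sibling and no diagram on the path has an active
site in $M$.

Consider the first vertex of the path whose interval extends beyond $r$. If
it is a product, the sibling contains $r+1$ and an active site of one of the
factors which is not to the right of $r$. If it is an $S$-diagram, its tails
meet the active set of its node, and again some sibling contains $r+1$ and an
active site not to the right of $r$. That site lies to the left of $M$. So
the sibling contains $M$, which is impossible. \qed

\pmn
Fix $q$, and let $\mathcal P$ be the set of leftmost and rightmost active
sites of the nodes in $\mathcal N_q$. Let $T(s)$ be the least number of
intervals of diameter less than $s$ that cover $\mathcal P$. By Lemma 4.1, at
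most $CT(L_q)$ of these nodes have $\diam\act v<L_q$.

Let $n_s$ count those with $s\le\diam\act v<2s$, where $s=2^iL_q$. By Lemma
4.1, we can pick $n_s/C$ of them with the hulls of their active sets more than
$2s$ apart. For each one, two intervals of an optimal cover at scale $s$ can
be merged into one of diameter less than $4s$. Thus $T(4s)\le T(s)-n_s/C$.
Summing over $i$ gives $|\mathcal N_q|\le CT(L_q)$.

So we can select $\mathcal N'_q\subset\mathcal N_q$, with
$|\mathcal N'_q|\ge c|\mathcal N_q|$, in which the rightmost active sites are
$C_4L_q$ apart, for a large constant $C_4$; or else the same holds for the
leftmost ones. We retain only the even or only the odd depths. By (4.1) this
can be done so that
$$\prod_q\delta_q^{|\mathcal N'_q|}\le e^{-c\kappa mw}.\eqno(4.2)$$

\subsection{Dependence on the parameters}

\begin{Lem} Consider two constructions, both successful before stage $q$.
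Suppose that within $CL_q$ of an interval they have the same blocks and cuts,
and parameters differing by at most $\delta_q$. Then the phases in the second
one can be chosen so that corresponding gates and rotations of stages before
$q$ in the interval differ by at most $\delta_q^{0.9}$.
\end{Lem}
\proof Changing the phases of $R_0$ conjugates the subsequent construction by
a constant diagonal unitary on $\Omega$. By (c), this only multiplies
coefficients by phases. It changes neither $D$ nor the success of a stage.

Let $\Delta_k$ be the supremum of $e^{mw(g)/100}\|c(g)-c'(g)\|_\infty$, and
of the differences of fields and zone terms, over the terms formed before
stage $k$ in the region that matters according to (d). Interpolating between
the bounds $C\delta_q$ and $2e^{-3m}$ gives $\Delta_0\le\delta_q^{0.98}$.

In Step 1, $\|K_B-K'_B\|\le e^{CL_k}\Delta_k$. The common cut is
$4^{-|\Omega|}$ away from both spectra, so the logarithms of the monodromies
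differ by at most $e^{CL_k}\Delta_k$. By (S2), their eigenvalues in each sector
are $e^{-\theta mL_k}$ apart. So, with suitable phases, the two versions of
$R(t)$ and of $D_\Omega$ differ by at most $e^{(C+\theta m)L_k}\Delta_k$.
Step 2 does not increase the supremum, by (3.3) and Lemma 3.1. In an
$S$-diagram, the resolvent identity and (S2) cost a factor
$e^{(C+4\theta m)L_k}$. In a product, the spare decay in (3.4) absorbs the
number of factors. Hence $\Delta_{k+1}\le e^{6\theta mL_k}\Delta_k$, and
$\Delta_q\le e^{12\theta mL_q}\delta_q^{0.98}\le\delta_q^{0.92}$. Summing the
at most $e^{CL_q}$ diagrams of a gate completes the proof. \qed

\subsection{The probability estimate}

For each $v\in\mathcal N'_q$ take the two configurations of its smallest
denominator. Form $O_v$ and $W_v$ from them as in (3.6), but at stage $q$. By
regularity no block of stage $q$ or later is nearby. Between stage $q$ and
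the stage of $v$, only diagrams of weight at least $0.9L_q$ are added to $D$
there. As $|W_v|\le CL_q^{10/9}$, (3.5) and (3.6) give
$$\|\cU_{W_v}O_v-O_v\|_2\le2\delta_q^2.\eqno(4.3)$$
By (S1) there is a parameter $p_v$, within $20L_q$ of the chosen extreme
active site, with
$$\rho_{p_v}\le Ae^{L_q},\qquad|\varphi_{O_v}(G_{p_v})|\ge e^{-L_q}.
\eqno(4.4)$$
The functional $\varphi_{O_v}$ vanishes on operators supported farther than
$CL_q$ from $\act v$. Order $\mathcal N'_q$ by the chosen extreme sites. By
(LR), the matrix $\varphi_{O_v}(G_{p_{v'}})$, $v,v'\in\mathcal N'_q$, is then
triangular, up to entries of size $2e^{-mL_q}$.

Now fix all discrete data. The blocks, truncated stages and cuts in
$x^{+CL_k}$ admit $e^{CL_k}$ choices. So does $g$, by Lemma 3.1, and so do the
selected nodes with their depths and denominators. Each $p_v$ admits
$C_Ae^{CL_q}$ choices. Let $\mathcal S$ be the set of all the $p_v$, and fix
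the other parameters of the window. Let $\Xi\subset[-1,1]^{\mathcal S}$ be the
set of values for which some construction has these data and satisfies (4.3)
and (4.4).

Consider a dyadic cube of side in $(\delta_q/2,\delta_q]$ which contains a
point $\om^0\in\Xi$, and let $\om\in\Xi$ be any point of the same cube. Write
$\delta=\delta_q$, fix $v\in\mathcal N'_q$, and mark the objects of $\om^0$ by
the superscript $0$. Lemma 4.2 gives $\|O_v-O_v^0\|_2\le\delta^{0.8}$. By (4.3),
$$\big|\langle O_v^0,(\cU^{0*}\cU-1)O_v\rangle\big|\le4\delta^2,
\qquad\hbox{while}\qquad
\cU^{0*}\cU-1=-i\sum_p(\om_p-\om^0_p)\ad G^0_p+O(\delta^{1.9}).$$
The last operator has norm at most $\delta^{0.9}$. Replacing $O_v$ by $O_v^0$,
we get
$$\Big|\sum_{p\in\mathcal S}(\om_p-\om_p^0)\,\varphi_{O^0_v}(G_p^0)\Big|
\le\delta^{1.6},\qquad v\in\mathcal N'_q.\eqno(4.5)$$
With $\delta^{3/2}$ on the right, these linear inequalities remain true after
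we delete the small entries mentioned above. They also extend to each cube
of the generation $\delta_{q+2}=\delta^{9/4}$ that meets $\Xi$ inside our
cube. Integrate first over the variables $p_v$, $v\in\mathcal N'_q$. By
triangularity and (4.4), these smaller cubes occupy a fraction at most
$$(4e^{L_q}\delta^{1/2})^{|\mathcal N'_q|}\le\delta^{|\mathcal N'_q|/4}$$
of our cube. Iterating over the retained depths, we see that $\Xi$ has
Lebesgue measure at most $2^{|\mathcal S|}\prod_q\delta_q^{|\mathcal N'_q|/4}$.

For large $m$, the densities and the choices of the $p_v$ cost at most
$\delta_q^{-1/8}$ per selected node. So (4.2) yields
$$\P(\mathcal M(x,k))\le e^{CL_k}e^{-c\kappa mw/8}\le e^{-c'mL_k},$$
where $w$ is replaced by its lower bound $0.9L_k$. \qed

\section{Counting and covering. Proof of Lemmas 3.1 and 3.3}

\subsection{Proof of Lemma 3.1}

A leaf created at stage $k$ has weight at least $0.9L_k$. By (3.1), the
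length of every leaf is therefore at most $C$ times its weight.

Next we show that the zones used by the rotation vertices of $g$ have total
length at most $Cw$, counted with multiplicity. If the root is a rotation
vertex, its zones are disjoint and lie in $I(g)$, and (a), (b), (3.1) give
the bound. Any other rotation vertex, of stage $k$, has survived Step 2. Its
child is either non-free and reaches another block, or has at least $0.9L_k$
alive sites. In both cases, for each block $B$ involved, the child contains
an interval of $0.9L_k$ sites of $N(B)$. By (3.1) and (3.2), at least $L_k/2$
of them lie in no $N(B')$ of an earlier stage, and so lie in footprints.
Charge $|\Omega|$ to these sites. Each site of each footprint is charged at
most once, since it determines $B$, and the leaf has at most one rotation
vertex of that stage above it. This proves the bound, and also that
$|I(g)|\le Cw$.

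It remains to describe $g$ by $Cw$ binary digits. At stage $j$ the tree has
at most $Cw/L_j$ vertices other than leaves. Its shape and the stages of these
vertices need $C\sum_j(j+1)w/L_j\le Cw$ digits. The monomials, lengths and
stages of the leaves need $Cw$ digits, and so do the new spins at rotation
vertices. An $S$-diagram of stage $j$ needs $C(j+1)$ digits for the relative
positions of its children, its endpoints and its remaining choices.

Finally, let $u$ be an iterated commutator with $l$ $S$-diagrams of stage $j$.
Their gates come in $C$ layers, and we order each layer from left to right.
So their cells are listed by at most $C$ sweeps across $I(u)$. All relative
positions in $u$ need $C(|I(u)|/L_j+l(j+1))$ digits. Distinct maximal
commutators of stage $j$ have disjoint sets of leaves, so together they need
$C(j+1)w/L_j$ digits. Summing over $j$, and adding the position of the given
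site, we obtain $Cw$. \qed

\subsection{Proof of Lemma 3.3}

We decompose the bad set into isolated clusters, in the manner of Fr\"ohlich
and Spencer \cite{FS}. Let $E_0=E_1$ be the union of the bad boxes. For
$n\ge1$, an {\it island} of $E_n$ is a non-empty subset of diameter at most
$12r_n$ which is at distance more than $r_{n+1}$ from the rest of $E_n$, and
can be covered by five intervals of diameter at most $6r_{n-1}$. Remove all
islands from $E_n$ to obtain $E_{n+1}$.

Let $q_n$ be the supremum over $x$ of the probability that $x\in E_n$ when
only boxes of length at most $r_n$ are used. This event depends on the
parameters in $x^{+3r_n}$. If $x\in E_{n+1}$, then $x\in E_n$ and one of two
things happens. Either some $y\in E_n$ has $6r_n<|x-y|\le2r_{n+1}$, or
$x^{+6r_n}$ contains five points of $E_{n-1}$ more than $6r_{n-1}$ apart. By
(3.7), a bad box longer than $r_{n-1}$ meets $x^{+3r_{n+1}}$ with probability
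at most $\exp(-c(m+r_{n-1}^{1/4}))$. Hence
$$q_{n+1}\le5r_{n+1}q_n^2+(13r_nq_{n-1})^5
+\exp\big(-c(m+r_{n-1}^{1/4})\big),\qquad q_0,q_1\le e^{-cm}.$$
Since $\log r_n=(1.9)^n\log m$, induction gives
$q_n\le\exp(-c'm(1.95)^n)$. Restoring the longer boxes, we get a bound of the
same form for the probability that $E_n$ comes within $r_{n+1}$ of $x$. By
the Borel--Cantelli lemma, each site has this property for only finitely many
$n$. In particular, every point of $E_1$ belongs to an island.

Cover each island of $E_n$ by at most five intervals as above, with endpoints
in the island. Their union is a block of level $n$. An island of $E_n$ is more
than $r_{n+1}$ away from the endpoints used for any other island of the same
or a higher level. So its block lies inside one of the intervals of that
other block, or is more than $r_{n+1}$ away from all of them. Keep the blocks
that are maximal under inclusion; almost surely every block lies in one. They
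cover $E_1$. They form an admissible family, because a block of level $n$ and
stage $k$ has $L_k^{7/6}\le2r_{n-1}^{3.55}\le r_{n+1}$. \qed

\section{Concluding remarks}

The drive enters the proof through Lemma 2.2, and its exponent matters. The
covering in Lemma 3.3 requires that a block of diameter $r$ be resolved on a
scale below $r^2$. We reach the scale $r^{1.6}$ by observing only the five
short pieces of the block, using the exact identity (2.3) to cross the gaps.
This identity is the reason why $\Phi$ must pause for a short time.

The drive in (III) may be smaller than any fixed power of $\gamma$, but its
law is special: it has infinitely many steps in each period. We have not
treated drives with finitely many random parameters per site, nor
perturbations of (1.2) which break the flip symmetry. Limited level
attraction for time-independent chains of finite range is not settled by our
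argument.

\end{document}
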